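\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Explosions in the coupled KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Coupled KPZ equation, explosions, singular stochastic PDE, blow-up.}

\begin{abstract}
We study the coupled Kardar--Parisi--Zhang equation on the circle, driven by
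space-time white noise, and give a negative answer to the question of global
existence. For an explicit open set of two-component couplings, the solution
explodes in arbitrarily short time with positive probability, whatever the
initial datum and the nondegenerate noise covariance. These equations
therefore have no stationary state. For the complex KPZ equation, which
belongs to this set, explosion has probability one and the explosion time has
an exponential tail, uniformly in the initial datum.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the coupled KPZ equation
\begin{equation}\label{kpz}
h_t=h_{xx}+\Gamma(h_x,h_x)+\sigma\xi,\qquad t>0,\quad x\in\T=\R/2\pi\mathbb Z .
\end{equation}
Here $h$ takes values in $\R^n$, the coupling
$\Gamma\colon\R^n\times\R^n\to\R^n$ is bilinear and symmetric, $\sigma$ is an
invertible matrix and $\xi$ is a vector of independent space-time white
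noises. Such systems describe the fluctuations of one-dimensional media with
several conserved quantities \cite{Sp,Roy}. The basic example is the model of
Erta\c s and Kardar \cite{EK} for a drifting elastic line, where $n=2$ and
\begin{equation}\label{EK}
\Gamma(u,u)=(\lambda_\parallel u_1^2+\lambda_\times u_2^2,\ 2\lambda_\perp u_1u_2).
\end{equation}

Since $h_x$ is only a distribution, \eqref{kpz} has to be renormalized. This
was done by Hairer \cite{H} for $n=1$, and by Kupiainen and Marcozzi \cite{KM}
and Funaki and Hoshino \cite{FH} for systems. These constructions give a
solution up to a possible explosion time. For $n=1$ the Cole--Hopf
transformation shows that this time is infinite \cite{H,GP}, and Sauer and
Steele \cite{SS} have recently proved global existence for the scalar
generalized KPZ equation. Less is known for systems. Under the so-called
trilinear condition on $\Gamma$ and $\sigma$, white noise is invariant for
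$h_x$. Solutions are then global for almost every initial datum \cite{FH}, and
hence for all of them by the strong Feller property of Hairer and Mattingly
\cite{HM}. These works leave open whether solutions are global, and whether a
stationary state exists, for an arbitrary coupling. To our knowledge no
example of explosion was available.

In this article we show that both questions have a negative answer on an open
set of couplings. In the family \eqref{EK} this set contains the region
\begin{equation}\label{region}
\lambda_\perp\lambda_\times<0,\qquad 2/3<\lambda_\parallel/\lambda_\perp<2 .
\end{equation}
The closest earlier result concerns the deterministic equation with
$\lambda_\parallel=\lambda_\perp=-\lambda_\times$. That equation is linearized
by a complex Cole--Hopf transformation, as observed in \cite{EK}, and
Pol\'a\v cik and \v Sver\'ak \cite{PS} obtained its singularities from the
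zeros of complex caloric functions. The other couplings that we treat have no
such transformation, and for them blow-up seems to be new even without noise.

Our plan comes from the work of Groisman and Saglietti \cite{GS} on a randomly
perturbed ODE with blow-up. They subtract a process that carries the noise.
They then find regions from which the remainder explodes quickly for
\emph{every} noise path of a given size, and show that the system enters these
regions. As they point out, truncation is of no help near the explosion, and
this last stretch needs a pathwise argument of its own. In \cite{GS} that
argument is a comparison with a one-dimensional inequality.

For \eqref{kpz} there is no comparison principle, and the noise acts at all
the scales that the singularity goes through. We regard the exponential of the
difference of two solutions as a moving plane curve, so that a collision of
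this curve with the origin is an explosion. Our main estimate says that a
suitably weighted tangent vector stays H\"older continuous, however close to
the origin the curve comes. The normal motion is then governed by a linear
equation with a degenerate weight, and this equation forces the collision. We
prove the estimate by the scaling method of Simon \cite{Si}, and treat the
noise as a rough path in the space variable, as in \cite{H}. The region of
explosion is reached by controlling the noise, a device used by de Bouard and
Debussche \cite{dBD} for the Schr\"odinger equation.

Section \ref{defr} recalls the local theory and states the results. Section
\ref{deter} contains the pathwise analysis. In Section \ref{estoc} we deduce
that explosions occur, and in Section \ref{total} we show that they have
probability one for the complex KPZ equation.

\section{Definitions and results}\label{defr}

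\subsection{Local solutions and their explosion time}

We represent $\T$ by $[-\pi,\pi]$ and write $[F]_a$ for the H\"older seminorm
of exponent $a$. For functions of $z=(t,x)$ it refers to the distance
$d(z,z')=|x-x'|+|t-t'|^{1/2}$. We fix $\delta\in(0,1/2)$ and $\gamma=2/5$.

Let $\xi^\ve$ be the convolution of $\xi$ in space with a smooth even
mollifier of width $\ve$. Given constant vectors $C_\ve$, let $h^\ve$ be the
solution, up to its explosion time $\tau_\ve$, of
\begin{equation}\label{approx}
h^\ve_t=h^\ve_{xx}+\Gamma(h^\ve_x,h^\ve_x)-C_\ve+\sigma\xi^\ve,
\qquad h^\ve(0)=h_0\in C^\delta(\T).
\end{equation}
Let $H=H^\ve$ and $Q=Q^\ve$ be the stationary solutions of
$H_t=H_{xx}+\sigma\xi^\ve$ and $Q_t=Q_{xx}+H_{xx}$, with the zero Fourier mode
removed. We denote by $\prec$ and $\circ$ the paraproduct and the resonant
product \cite{GIP}. The following is all that we use from the local theory.

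\begin{teo}[Funaki and Hoshino \cite{FH}; see \cite{HM} for the Markov
property]\label{local}
The $C_\ve$ can be chosen so that the following holds.
\begin{enumerate}
\item[(i)] There is a strong Markov process $h$, defined up to a time
$\tau>0$, such that $h^\ve\to h$ in probability, locally uniformly on
$[0,\tau)\times\T$, and $\PP(\tau_\ve\le t<\tau)\to0$ for every $t$. If
$\tau<\infty$ then $[h(t)]_\delta\to\infty$ as $t\uparrow\tau$.
\item[(ii)] For every $R$ and every small enough $t_0>0$ there is $K$ with
this property. If $[h_0]_\delta\le R$ and $\ve$ is small, then with
probability at least $1/2$ we have $\tau_\ve>2t_0$ and, at all times in
$[t_0,2t_0]$,
\[
[H]_\gamma+[Q]_\gamma+[h^\ve-H]_{3/4}
+\max_{i,j}\|Q^i\circ H^j_x\|_{C^{2\gamma-1}}\le K .
\]
\end{enumerate}
\end{teo}

Part (ii) is the bound given by the fixed point argument that constructs $h$.
Indeed, $h^\ve-H$ is a sum of terms of regularity at least $1^-$, and the
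resonant products are among the driving terms. We call $h$ the solution of
\eqref{kpz} and $\tau$ its \emph{explosion time}.

\subsection{A class of couplings}

Let $n=2$ and identify $\R^2$ with $\C$.

\begin{defi}
We denote by $\mathcal E$ the set of couplings which, after a real linear
change of the unknown, take the form
\begin{equation}\label{normal}
\Gamma(u,u)=u^2+\ell(u)\,u,\qquad \ell(u)=p\Re u+q\Im u,
\end{equation}
with $p>-1/2$ and $q\in\R$. The case $\ell=0$ is the \emph{complex KPZ
equation}.
\end{defi}

\begin{lema}
The set $\mathcal E$ is open in the space of all two-component couplings. It
contains \eqref{EK} whenever \eqref{region} holds.
\end{lema}

\begin{proof}
Consider the cubic form $\det(u,\Gamma(u,u))$. For \eqref{normal} it equals
$|u|^2\Im u$. For a nearby coupling it is still the product of a definite
quadratic form and a linear form. A linear change of the unknown close to the
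identity therefore brings it back to $|u|^2\Im u$. After this change
$\Gamma(u,u)-u^2$ is parallel to $u$ for all $u$, so it equals $\ell'(u)u$
with $\ell'$ linear and close to $\ell$.

For the second claim, put $u=c_1u_1+ic_2u_2$ and $q=0$ in \eqref{normal}. This
gives \eqref{EK} with $\lambda_\parallel=(1+p)c_1$,
$2\lambda_\perp=(2+p)c_1$ and $\lambda_\times=-c_2^2/c_1$.
\end{proof}

The normal form \eqref{normal} reflects the known fact that planar connections
with constant Christoffel symbols are projectively flat \cite{BGG}.

\subsection{Main results}

Our first theorem shows that no initial datum gives an almost surely global
solution.

\begin{teo}\label{main}
Let $\Gamma\in\mathcal E$ and let $\sigma$ be invertible. For all $R,t>0$,
\[
\inf_{[h_0]_\delta\le R}\PP_{h_0}(\tau\le t)>0 .
\]
\end{teo}

The Markov property turns this into a statement about almost every trajectory.

\begin{cor}\label{nostat}
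Under the same assumptions, $[h(t)]_\delta\to\infty$ as $t\uparrow\tau$ almost
surely, for every $h_0$. There is no initial law for which $h_x$ is a
stationary process.
\end{cor}

For the complex KPZ equation we can also exclude divergence in infinite time.

\begin{teo}\label{as}
If $\ell=0$ and $\sigma$ is invertible, there are $c,C>0$ such that
$\PP_{h_0}(\tau>t)\le Ce^{-ct}$ for all $h_0$ and $t$. In particular
$\PP_{h_0}(\tau<\infty)=1$.
\end{teo}

Examples with any number $n\ge2$ of components follow, since it is enough that
two of them form a closed system of this kind. We do not prove that explosion
has probability one when $\ell\ne0$, and we make no claim for $p\le-1/2$.

\section{The deterministic system}\label{deter}

From now on $\Gamma$ is given by \eqref{normal} with $p>-1/2$. The difference
$w=\tilde h^\ve-h^\ve$ of two solutions of \eqref{approx} with the same noise
satisfies
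\begin{equation}\label{w}
w_t=w_{xx}+w_x^2+\ell(w_x)w_x+Bw_x,
\end{equation}
where $B=2\Gamma(h_x^\ve,\cdot)$ is a field of real $2\times2$ matrices. In
this section we study \eqref{w} for a fixed $B$. Coefficients and solutions
are periodic and smooth in $x$, with all $x$-derivatives jointly continuous.
Our estimates depend on $B$ only through the constant in the next definition.
Integrals $\int_x^y$ are taken in space at a fixed time $t$.

\begin{defi}
The field $B$ is \emph{$K$-admissible} on a time interval if there is a matrix
field $P$ with $P_t=P_{xx}+B_x$ and $[P]_\gamma\le K$ such that, for all $t$
and $|x-y|\le1$,
\[
\Big|\int_x^yB\Big|\le K|x-y|^\gamma,\qquad
\Big|\int_x^yB\,(P-P(t,x))\Big|\le K^2|x-y|^{2\gamma}.
\]
\end{defi}

We fix exponents
\[
b=\frac p{1+p}\in(-1,1),\qquad 0<\alpha<\min(1/3,1+b),\qquad\beta=\alpha/4 .
\]
Constants $c,C$, and those implicit in $\asymp$, may depend on $p,q,\alpha$
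and $K$.

\subsection{A linear estimate}

On a strip $[t_0,t_1]\times\R$ with $t_1-t_0\le2r^2$ we put
\[
\D F(t)=\partial_x\int_{t_0}^te^{(t-t')\partial_x^2}F(t')\,dt',\qquad
\|Y\|_r=\sup|Y|+r^{2\gamma}[Y]_{2\gamma}.
\]
The usual heat kernel bounds give $\|\D F\|_r\le Cr\sup|F|$.

\begin{lema}\label{linear}
There is $r_0=r_0(K)>0$ with the following property. Let $r\le r_0$ and let
$B$ be $K$-admissible. Let $U$ be bounded on the strip together with its first
derivatives, and vanish for $t\le t_0+r^2$. Put $V=\D(BU)$ and $Y=U-V$. Then
\[
r^{-\gamma}\sup|V|+[V]_\gamma\le C\|Y\|_r,\qquad
\Big|\int_x^yBU\Big|\le C\|Y\|_r|x-y|^\gamma\quad\text{if }|x-y|\le r.
\]
\end{lema}

\begin{proof}
By parabolic scaling we may take $r=1$ and replace $K$ by
$k=Kr^\gamma\le1$. Let
\[
\mathcal R(z,z')=U(z')-U(z)-(P(z')-P(z))U(z),\qquad
\U=\sup|U|+[U]_\gamma+\sup\frac{|\mathcal R(z,z')|}{d(z,z')^{2\gamma}}<\infty .
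\]
At a fixed time put $\Xi(x,y)=\int_x^yB(\mathrm{Id}+P-P(x))\,U(x)$. Then
\[
\Xi(x,x')+\Xi(x',y)-\Xi(x,y)=\Big(\int_{x'}^yB\Big)\mathcal R(x,x')
+\Big(\int_{x'}^yB(P-P(x'))\Big)(U(x')-U(x)).
\]
For $x<x'<y\le x+1$ this is at most $2k\U|x-y|^{3\gamma}$. As $3\gamma>1$, the
sewing lemma \cite[Lemma 4.2]{FrH} bounds $\int_x^yBU-\Xi(x,y)$ by
$Ck\U|x-y|^{3\gamma}$. Hence, for $|x-y|\le1$,
\begin{equation}\label{sew}
\Big|\int_x^yB(U-U(t,x))\Big|\le Ck\U|x-y|^{2\gamma},\qquad
\Big|\int_x^yBU\Big|\le Ck\U|x-y|^\gamma .
\end{equation}
Longer intervals are handled by subdivision. An integration by parts against
the heat kernel now gives $\sup|V|\le Ck\U$. In the same way, for fixed $z$
and $F=B(U-U(z))$,
\[
\big|\partial_x^je^{\nu\partial_x^2}F(t'')(y)\big|\le
Ck\U\,\nu^{(\gamma-1-j)/2}\big(\sqrt\nu+d(z,(t'',y))\big)^\gamma,
\qquad j=1,2,3,\quad\nu\le2 .
\]
Let $d=d(z,z')\le1/2$. In $\D F(z')-\D F(z)$ we use this bound with $j=1$ for
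times later than $\min(t,t')-d^2$. For earlier times we use the mean value
theorem and $j=2,3$. We obtain
\begin{align*}
|\D F(z')-\D F(z)|&\le Ck\U\Big(d^\gamma\int_0^{2d^2}\nu^{\gamma/2-1}\,d\nu
+\int_{d^2}^\infty\big(d\,\nu^{\gamma-3/2}+d^2\nu^{\gamma-2}\big)\,d\nu\Big)\\
&\le Ck\U d^{2\gamma}.
\end{align*}
Moreover $V=\D F+\big(P-e^{(\cdot-t_0)\partial_x^2}P(t_0)\big)U(z)$. If
$U(z)\ne0$ then $t,t'\ge t_0+3/4$, and at such times the first derivatives of
the caloric term are at most $Ck$. Therefore
\[
|V(z')-V(z)-(P(z')-P(z))U(z)|\le Ck\U d^{2\gamma}.
\]
For $d>1/2$ the same inequality follows from the bound on $\sup|V|$. We
conclude that $[V]_\gamma\le Ck\U$ and $\U\le C\|Y\|_1+Ck\U$. For small $k$
this gives $\U\le C\|Y\|_1$. The lemma follows from \eqref{sew} and the bounds
on $V$ by scaling back.
\end{proof}

\subsection{The region of explosion}

To a function $w$ we associate
\[
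\theta=\Im w,\qquad\zeta=e^w,\qquad\rho=e^{\ell(w)}=|\zeta|^pe^{q\theta},
\qquad W=\rho\zeta,\qquad J=Ww_x .
\]
Let $I$ be a primitive in $x$ of $W\cdot(Bw_x)$. Since
$J_x=W(w_{xx}+\Gamma(w_x,w_x))$, equation \eqref{w} becomes
\begin{equation}\label{sys}
\rho\,\zeta_x=J,\qquad\rho\,\zeta_t=(J+I)_x .
\end{equation}
In terms of the real linear map $Av=v+e^{i\theta}\ell(e^{-i\theta}v)$, which
is bounded, this reads
\begin{equation}\label{sysW}
W_x=AJ,\qquad W_t=A(J+I)_x .
\end{equation}

\begin{lema}\label{graph}
Suppose that $|J-1|\le1/4$ and $|\theta|\le C$ on a compact interval, and let
$x_0$ minimize $|\Re\zeta|$ there. Then $|W(x)|\asymp|W(x_0)|+|x-x_0|$ on this
interval.
\end{lema}

\begin{proof}
Since $\rho\zeta_x=J$, the curve $\zeta$ is a graph over $s=\Re\zeta$ with
slope at most $1/3$, and $dx\asymp|\zeta|^pds$. With $v=|s-s(x_0)|$ we have
$|\zeta|\ge v$ and $|\zeta-\zeta(x_0)|\le2v$. Thus
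$|\zeta|\asymp|\zeta(x_0)|+v$, and integration gives
$|\zeta(x_0)|^{1+p}+|x-x_0|\asymp|\zeta|^{1+p}\asymp|W|$.
\end{proof}

For $0<\lambda\le1/20$, let $\Theta^\lambda$ be the set of smooth
$w_0\colon\T\to\C$ such that
\begin{gather*}
w_0(0)=\log\lambda+\frac{i\pi}2,\qquad
\sup_{|x|\le2}\Big|J_0(x)-1+\frac i{20}\sgn(x)|x|^\alpha\Big|<\lambda,\\
\sup|J_0|+[J_0]_\alpha+\sup_{|x|\ge1}|w_0|<M .
\end{gather*}
Thus $\zeta_0$ passes just above the origin and bends downwards on both sides.

We fix $M=M(p,q,\alpha)$ so that all these sets are nonempty. To see that this
is possible, smooth out $1-\frac i{20}\sgn(x)|x|^\alpha$ near $0$ to get
$J_0$, and solve $W_0w_0'=J_0$ from the prescribed value at $0$. The curve
$\zeta_0$ meets the imaginary axis only at $i\lambda$, so its argument is
bounded. Lemma \ref{graph} gives $|W_0|\asymp\lambda^{1+p}+|x|$. Hence $w_0$
exists on $[-2,2]$ and is bounded in $C^2$ on $1\le|x|\le2$, uniformly in
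$\lambda$. It remains to extend it to $\T$.

The rest of the section is devoted to the following statement.

\begin{prop}\label{trap}
Given $K,T>0$ there is $\lambda>0$ such that, if $B$ is $K$-admissible on
$[0,T]$, then \eqref{w} has no solution on $[0,T]$ with
$w(0)\in\Theta^\lambda$.
\end{prop}

We call a solution on $[0,T]$ \emph{tame} if $T\le1$, if
$w(0)\in\Theta^\lambda$ for some $\lambda$, and if
\[
N(T):=\sup|J-J_0|+[J-J_0]_\beta+\sup_{|x|\ge1}|w-w_0|
+\sup\frac{|W(t,x)-W(t',x)|}{|t-t'|^{1/2}}\le\frac1{10},
\]
where all times range over $[0,T]$. The bounds below do not depend on $\lambda$
or $T$.

For a tame solution $|J-1|\le1/4$ on $[-2,2]$. On this interval $\zeta(t)$ is
a graph avoiding the origin, so $\theta$ varies by at most $2\pi$. It follows
that $\theta$ is bounded on $\T$, that $\rho\asymp|W|^b$, and that Lemma
\ref{graph} applies on $[-2,2]$ with a point $x_0(t)$. Since $|W|\asymp1$ for
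$|x|\ge1$, we get
\begin{equation}\label{basic}
c\operatorname{dist}(x,x_0(t))\le|W(t,x)|\le C,\qquad [W]_1+[J]_\beta\le C .
\end{equation}

\begin{lema}\label{noise}
A tame solution satisfies, for $|x-y|\le1$,
\begin{align}
|I(t,y)-I(t,x)|&\le C\big(|x-y|^\gamma+|x-y|\,t^{(\gamma-1)/2}\big),\label{I}\\
|W(t,x)-W(t',x)|&\le C|t-t'|^{1/(2-\beta)}.\label{Wt}
\end{align}
\end{lema}

\begin{proof}
Fix $z=(t,x)$ with $t>0$. Put $L=|W(z)|$ and $r=c\min(L,\sqrt t)$. If $c$ is
small then $r\le r_0$ and, by \eqref{basic}, $|W-W(z)|\le L/2$ on
$[t-2r^2,t]\times[x-2r,x+2r]$. As $w$ is a real linear function of $\log W$,
we have $[w]_1\le C/L$ on this rectangle.

Let $\chi$ be a cutoff adapted to the rectangle, vanishing before time $t-r^2$
and equal to one on $\{t\}\times[x-r,x+r]$. Put $v=\chi(w-w(z))$ and
$U=\chi w_x$. Then $v_t=v_{xx}+BU+F$, where
\[
F=\chi\Gamma(w_x,w_x)-2\chi_xw_x+(\chi_t-\chi_{xx})(w-w(z)),\qquad
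|F|\le\frac C{rL}.
\]
So $Y=U-\D(BU)=\D F-\chi_x(w-w(z))$ satisfies $\|Y\|_r\le C/L$. By Lemma
\ref{linear}, $|\int_x^yBw_x|\le CL^{-1}|x-y|^\gamma$ for $|x-y|\le r$. Since
$|W|\le2L$ and $|W_x|\le C$, an integration by parts gives
$|I(t,y)-I(t,x)|\le C|x-y|^\gamma$ for such $y$.

By \eqref{basic}, any interval of length $l\le1$ can be cut into intervals of
this kind. We need at most $C(1+l/\sqrt t)$ of length comparable to
$\min(l,\sqrt t)$ and, near $x_0(t)$, a bounded number of each smaller dyadic
length. Summing proves \eqref{I}.

Now let $\varphi$ be supported in an interval of length $l\le1$, with
$|\varphi|+l|\varphi'|\le1$. Let $\bar x$ be the point of this interval
closest to $x_0(t)$. As $|\theta_x|\le C/|W|$, we have
$|(\varphi A)_x|\le C/|x-\bar x|$. With $E=J+I$, \eqref{sysW} yields
\[
\Big|\frac d{dt}\int\varphi W\Big|=\Big|\int(\varphi A)_x\,(E-E(t,\bar x))\Big|
\le C\big(l^\beta+l\,t^{(\gamma-1)/2}\big).
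\]
Comparing $W$ with its average at scale $l$ we find
\[
|W(t,x)-W(t',x)|\le C\big(l+l^{\beta-1}|t-t'|+|t-t'|^{(1+\gamma)/2}\big).
\]
The choice $l=|t-t'|^{1/(2-\beta)}$ proves \eqref{Wt}.
\end{proof}

\subsection{Limits under rescaling}

We extend tame solutions to $t<0$ by $w=w_0$ and $I=-J_0$. This preserves
\eqref{sys}, \eqref{basic} and \eqref{Wt}. Take tame solutions $w_n$, points
$z_n=(t_n,x_n)$, scales $r_n\to0$ and numbers $j_n\in\C$ with $|j_n-1|\le1/4$.
Define
\[
\hat w_n(t,x)=w_n(t_n+r_n^2t,\,x_n+r_nx)+c_n,\qquad
c_n+\ell(c_n)=-\log(r_nj_n),
\]
with the principal logarithm. Then \eqref{sys} and \eqref{sysW} hold for the
associated quantities, and
\[
\hat W_n=\frac{W_n}{r_nj_n},\qquad\hat J_n=\frac{J_n}{j_n},\qquad
\hat I_n=\frac{I_n}{j_n}
\]
at corresponding points. We normalize the primitives by $\hat I_n(t,0)=0$.

We work on $(-\infty,0]\times\R$, except at the very end, where $t_n=0$ and we
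work on $[0,1]\times\R$. All bounds and limits for rescaled functions are
meant on compact sets, and we pass to subsequences freely. By \eqref{basic},
\eqref{I} and the bound on $[J_0]_\alpha$,
\begin{equation}\label{Ihat}
\hat J_n-\hat J_n(0)\to0\ \text{ uniformly},\qquad
\|\hat I_n\|_{L^1_tL^\infty_x}=O(r_n^\alpha).
\end{equation}
On $[0,1]\times\R$ the extension plays no role, and the last norm is
$O(r_n^\gamma)$.

By a \emph{weight} we mean either $\rho_*\equiv1$, with $x_*$ arbitrary, or a
function $\rho_*(x)\asymp(m+|x-x_*|)^b$ with $m\ge0$. Both $\rho_*$ and
$1/\rho_*$ are locally integrable, because $p>-1/2$. We write
$a_n\Rightarrow1/\rho_*$ if $a_n\to1/\rho_*$ in $L^\infty_tL^1_x$ and, away
from the line $x=x_*$, the convergence is uniform and $\partial_xa_n$ is
bounded.

\begin{lema}\label{weight}
Assume $(2-|x_n|)/r_n\to\infty$. Then $k_n/\hat\rho_n\Rightarrow1/\rho_*$ for
some constants $k_n>0$ and some weight $\rho_*$. If $\hat W_n(0)$ is bounded
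we can take $k_n=1$, and $\hat W_n$, $\hat\zeta_n$ converge uniformly to
functions of $x$ alone.
\end{lema}

\begin{proof}
The $\hat W_n$ are uniformly Lipschitz. If $|\hat W_n(0)|\to\infty$, then
$[\hat w_n]_1\to0$ and we take $k_n=\hat\rho_n(0)$, $\rho_*\equiv1$.

Otherwise $\hat W_n\to W_*$. The limit is independent of time by \eqref{Wt},
and $|W_*|\asymp m+|x-x_*|$ by Lemma \ref{graph}. Away from $x_*$ the
$\hat w_n$ are bounded and Lipschitz. They converge, and the limit $w_*$ is
independent of time because $w_*+\ell(w_*)$ is a continuous logarithm of
$W_*$. Near $x_*$ we use $|\hat\zeta_n|\asymp|\hat W_n|^{1/(1+p)}$ and
$1/\hat\rho_n\asymp|\hat W_n|^{-b}$. The latter functions are uniformly
integrable in $x$, by \eqref{basic} and $b<1$.
\end{proof}

\begin{lema}\label{limit}
Let $G_n$ be real functions with $G_n(0)=0$ and
\[
\partial_xG_n=a_n\phi_n+e_n,\qquad
\partial_tG_n=a_n\,\partial_x(\phi_n+\iota_n).
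\]
Assume that $a_n\Rightarrow1/\rho_*$, that $\phi_n$ converges uniformly to a
continuous $\phi$, and that $e_n\to0$ in $L^\infty_tL^1_x$. If $\iota_n$ is
bounded in $L^1_tL^\infty_x$, then $G_n$ is bounded. If $\iota_n\to0$ in that
space, then $G_n$ converges uniformly to a continuous $G$ such that, in the
sense of distributions,
\begin{equation}\label{lin}
\rho_*G_x=\phi,\qquad(\rho_*G)_t=\phi_x .
\end{equation}
\end{lema}

\begin{proof}
We have $\partial_xG_n\to\phi/\rho_*$ in $L^\infty_tL^1_x$. For Lipschitz
$\varphi(x)$ compactly supported away from $x_*$,
\[
\frac d{dt}\int\varphi G_n=-\int(\varphi a_n)_x(\phi_n+\iota_n).
\]
These two facts give boundedness, and compactness when $\iota_n\to0$. As
$(\varphi a_n)_x$ converges weakly-$*$, we can pass to the limit. Replacing
$\varphi$ by $\rho_*\varphi$ gives the second equation off the line $x=x_*$.

To cross the line, multiply a test function $\varphi(t,x)$ by
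$1-\chi((x-x_*)/\kappa)$, with $\chi$ a cutoff, and let $\kappa\to0$. The
derivative of this factor is bounded in $L^1$, has integral zero and
concentrates at $x_*$. Since $\phi\varphi$ is continuous, its contribution
vanishes.
\end{proof}

By \eqref{sys}, the identities in Lemma \ref{limit} hold, for any $\eta_n>0$,
with $e_n=0$ and
\begin{equation}\label{choice}
G_n=\frac{k_n\Im(\hat\zeta_n-\hat\zeta_n(0))}{\eta_n},\quad
a_n=\frac{k_n}{\hat\rho_n},\quad\phi_n=\frac{\Im\hat J_n}{\eta_n},\quad
\iota_n=\frac{\Im\hat I_n}{\eta_n}.
\end{equation}

\begin{lema}\label{liouville}
If \eqref{lin} holds on $(-\infty,0]\times\R$ and $\phi$ is globally H\"older
with an exponent in $(0,\alpha]$, then $\phi$ is constant.
\end{lema}

\begin{proof}
By \eqref{lin}, $G$ grows at most polynomially. After a mollification and a
shift in time, we may assume it is smooth in $t$. Let
$S_R=(-R^2,0)\times(-R,R)$. Testing the equation with $\chi^2G_t$ and
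$\chi^2G$, for cutoffs $\chi$, we get
\[
\iint_{S_R}\rho_*G_t^2\le\frac C{R^2}\iint_{S_{2R}}\rho_*G_x^2
\le\frac C{R^4}\iint_{S_{4R}}\rho_*G^2 .
\]
The time derivatives of $G$ solve the same equation. Iterating and letting
$R\to\infty$ shows that $G$ is a polynomial in $t$. So is $\phi$, which is
then independent of $t$ by its growth. Hence $G_t$ is a constant $c$ and
$\phi_x=c\rho_*$. Since $\alpha<\min(1,1+b)$, the growth of $\phi$ in $x$
forces $c=0$.
\end{proof}

\subsection{Regularity of the tangent vector}

We can now improve on the definition of tameness. The direction of $J$ has to
be estimated before its modulus, and with a better exponent.

\begin{prop}\label{holder}
Tame solutions satisfy $[\arg J]_\alpha\le C$ on $\{|x|\le3/2\}$, and
$[J]_{2\beta}\le C$ on the whole circle.
\end{prop}

\begin{proof}
\textbf{1}. Let $S$ be the supremum of
$(2-|x|)\,|\arg J(z)-\arg J(z')|/d(z,z')^\alpha$ over $|x|,|x'|\le2$ and
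$t'\le t$. Suppose that $S_n\to\infty$ along a sequence of tame solutions.
Choose $z_n,z_n'$ giving at least $S_n/2$ and put $r_n=d(z_n,z_n')$. Then
$2-|x_n|\ge cS_nr_n^\alpha$, so $r_n\to0$ and $(2-|x_n|)/r_n\to\infty$.

Rescale with $j_n=J_n(z_n)$ and let $\eta_n=S_nr_n^\alpha/(2-|x_n|)$. The
functions $\arg\hat J_n/\eta_n$ converge to a nonconstant $\phi$ with
$[\phi]_\alpha\le1$. Since $\hat J_n\to1$, the $\phi_n$ in \eqref{choice} have
the same limit, and $\iota_n\to0$ by \eqref{Ihat}. Lemmas \ref{weight},
\ref{limit} and \ref{liouville} give a contradiction. This proves the first
bound.

\smallskip
\noindent\textbf{2}. Suppose now that $S_n=[J_n]_{2\beta}\to\infty$. Choose
$z_n,z_n'$ and $r_n\to0$ in the same way, and put $\eta_n=S_nr_n^{2\beta}$.
For any allowed choice of $j_n$, the functions
$\psi_n=(\hat J_n-\hat J_n(0))/\eta_n$ converge to a nonconstant $\psi$ with
$[\psi]_{2\beta}<\infty$, and $\hat I_n/\eta_n\to0$ in $L^1_tL^\infty_x$.

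Assume first that $|W_n(z_n)|/r_n\to\infty$, and take $j_n=1$. Put
$a_n=\hat W_n(0)/\hat W_n$ and $E_n=\psi_n+\hat I_n/\eta_n$. By \eqref{sys}
and \eqref{sysW}, the identity
$\partial_t\partial_x\hat w_n=\partial_x\partial_t\hat w_n$ can be written as
\[
\partial_t(a_n\psi_n)=\partial_x(a_n\partial_xE_n)
+\hat J_n(0)\,a_n\hat W_n^{-1}\hat A_n\,\partial_xE_n .
\]
Both $a_n-1$ and the coefficient of the last term tend to zero together with
their $x$-derivatives. Hence $\psi$ is an ancient caloric function of
sublinear growth. It must be constant, which is a contradiction.

\smallskip
\noindent\textbf{3}. It remains to treat the case where $|W_n(z_n)|/r_n$ is
bounded. Then $|x_n|<1$ for large $n$, and we take $j_n=J_n(z_n)$. By Step 1,
$\Im\hat J_n/r_n^\alpha$ converges. In particular $\psi$ is real. The first
conclusion of Lemma \ref{limit}, applied to \eqref{choice} with $r_n^\alpha$
in place of $\eta_n$, gives
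\begin{equation}\label{flat}
\Im(\hat\zeta_n-\hat\zeta_n(0))=O(r_n^\alpha).
\end{equation}
The abscissa $s_n=\Re\hat\zeta_n$ converges to a strictly increasing function
of $x$ alone. Let $\varrho_n(t,s)$ be the value of $\hat\rho_n(t,\cdot)$ at
the point with abscissa $s$.

For $s\ne0$ the corresponding point of the curve moves along a vertical line
that misses the origin. On this line its argument is a fixed continuous
branch. On bounded sets $|\zeta|^pe^{q\theta}$ is at most $C|s|^{-1/2}$, and
its vertical derivative is at most $C|s|^{-3/2}$. So \eqref{flat} implies
\begin{equation}\label{L1}
\int|\varrho_n(t,s)-\varrho_n(0,s)|\,ds\le
C\int\min\big(|s|^{-1/2},r_n^\alpha|s|^{-3/2}\big)\,ds
\le Cr_n^{\alpha/2}=o(\eta_n).
\end{equation}
Now define
\[
G_n=\frac1{\eta_n}\Big(\int_{s_n(0)}^{s_n}\varrho_n(0,s)\,ds-x\Big),\qquad
a_n=\frac{\varrho_n(0,s_n)}{\hat\rho_n}.
\]
By \eqref{sys}, the identities of Lemma \ref{limit} hold with
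$\phi_n=\Re\psi_n$, $\iota_n=\Re\hat I_n/\eta_n$ and $e_n=(a_n-1)/\eta_n$.
Since $dx\asymp\hat\rho_n\,ds$, \eqref{L1}shows that $e_n\to0$ in $L^\infty_tL^1_x$. Together with Lemma \ref{weight} it
also gives $a_n\Rightarrow1$. By Lemmas \ref{limit} and \ref{liouville},
$\psi$ is constant, again a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{trap}}

\textbf{1}. By Proposition \ref{holder} and \eqref{Wt}, a tame solution
satisfies $N(T)\le CT^\kappa$ for some $\kappa>0$. Hence $N(T)\le1/20$ if
$T\le T_0$, where $T_0$ does not depend on $\lambda$. For any solution, $N$ is
continuous and $N(0+)=0$. It follows that every solution on $[0,T]$ with
$T\le T_0$ and $w(0)\in\Theta^\lambda$ is tame.

\smallskip
\noindent\textbf{2}. Suppose the proposition is false. Then for some
$T\le T_0$ there are tame solutions $w_n$ on $[0,T]$ with
$w_n(0)\in\Theta^{\lambda_n}$ and $\lambda_n\to0$. We rescale on
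$[0,1]\times\R$ with
\[
z_n=0,\qquad j_n=1,\qquad r_n=1/\log(1/\lambda_n),\qquad\eta_n=r_n^\alpha .
\]
Then $\hat W_n(0)\to0$ and $\hat\zeta_n(0)=o(\eta_n)$. In \eqref{choice} the
$\phi_n$ converge by Proposition \ref{holder}, and $\iota_n\to0$ because
$\gamma>\alpha$. So $\Im\hat\zeta_n/\eta_n$ converges to a solution $G$ of
\eqref{lin} with $m=x_*=0$ and $[\phi]_\alpha<\infty$. By the definition of
$\Theta^\lambda$ we have $\phi(0,x)=-\sgn(x)|x|^\alpha/20$. Therefore
\begin{equation}\label{neg}
G(0,x)=\int_0^x\frac{\phi(0,y)}{\rho_*(y)}\,dy<0\qquad\text{for }x\ne0 .
\end{equation}

The limit of $\hat\zeta_n$ is real, so the limit of $\hat\theta_n$ is a
constant multiple of $\pi$ on each half-line. By \eqref{sysW},
$W_*=(1+p)x$. Thus $\rho_*=c_\pm|x|^b$ for $\pm x>0$, with $c_\pm>0$. The
function
\[
g(t,x)=(1-t)^{-(1+b)/2}\exp\Big(-\frac{x^2}{4(1-t)}\Big)
\]
solves $\rho_*g_t+(\rho_*g_x)_x=0$, and $\rho_*g_x$ is absolutely continuous
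across $x=0$. Since $G$ grows at most polynomially, $\int\rho_*Gg\,dx$ is
constant for $t\in[0,1)$. It is negative by \eqref{neg}, and it tends to a
positive multiple of $G(1,0)$ as $t\to1$. Hence $G(1,0)<0$.

\smallskip
\noindent\textbf{3}. For large $n$ and all $t\in[0,1]$, the function
$\Re\hat\zeta_n(t,\cdot)$ is increasing on $[-1,1]$, negative at $-1$ and
positive at $1$. Its zero $y_n(t)$ is continuous in $t$, and $y_n(1)\to0$. The
number $\Im\hat\zeta_n(t,y_n(t))$ is positive at $t=0$. It never vanishes,
because $\hat\zeta_n$ is an exponential. Dividing by $\eta_n$ and letting
$n\to\infty$ we get $G(1,0)\ge0$, which contradicts Step 2. \qed

\section{Explosions in the stochastic equation}\label{estoc}

In this section we check that the drift produced by the noise is admissible,
and that a smooth force takes the solution into $\Theta^\lambda$.

\begin{lema}\label{adm}
On the event of Theorem \ref{local}(ii), $B=2\Gamma(h^\ve_x,\cdot)$ is
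$K'$-admissible on $[t_0,2t_0]$, with $K'$ independent of $\ve$ and $h_0$.
\end{lema}

\begin{proof}
Put $H'=h^\ve-H$ and solve $Q'_t=Q'_{xx}+H'_{xx}$ with $Q'(t_0)=0$. Schauder
estimates give $[Q']_{3/4}+[Q]_\gamma\le C$ in space and time. We take
$P=2\Gamma(Q+Q',\cdot)$. Only the iterated integral needs an argument. The
terms that contain $H'$ or $Q'$ are Young integrals, as $\gamma+3/4>1$. For
the remaining one we write, componentwise,
\[
QH_x=(Q\prec H)_x-Q_x\prec H+H_x\prec Q+Q\circ H_x .
\]
The last three terms are bounded in $C^{2\gamma-1}$, so their integrals over
$[x,y]$ are $O(|x-y|^{2\gamma})$. The increment of $Q\prec H$ over $[x,y]$ is
$Q(x)(H(y)-H(x))+O(|x-y|^{2\gamma})$, by \cite[Appendix B]{GIP}.
\end{proof}

\begin{lema}\label{control}
Given $K,\lambda,T$, there are $T_1\le T$ and a smooth function $f$ supported
in $(0,T_1)\times\T$ with the following property. Let $B$ be $K$-admissible,
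let $\ve$ be small, and let $w$ solve \eqref{w} on $[0,T_1]$ with the
additional forcing $f^\ve$ and $w(0)=0$. Then $w(T_1)\in\Theta^\lambda$ up to
an additive constant. Here $f^\ve$ is the spatial mollification of $f$.
\end{lema}

\begin{proof}
Fix $\bar w\in\Theta^\lambda$ and $\chi\in C_c^\infty(1,2)$ with $\int\chi=1$.
Let $T_1=2r^2$ and $f=r^{-2}\chi(t/r^2)\bar w$. Then $U=w_x$ vanishes for
$t\le r^2$ and
\[
U=\D f^\ve+\D\Gamma(U,U)+\D(BU),\qquad\|\D f^\ve\|_r\le C(\bar w).
\]
By Lemma \ref{linear}, $\sup|U|\le C(\bar w)+Cr\sup|U|^2$ on each interval
$[0,t]$ with $t\le T_1$. By continuity in $t$, $U$ is bounded uniformly for
small $r$. The same lemma then shows that $\D\Gamma(U,U)+\D(BU)$ is bounded in
$C^\gamma$ and uniformly $O(r^\gamma)$. So it tends to zero in $C^\alpha$.
Hence $w_x(T_1)\to\bar w'$ in $C^\alpha$ as $r,\ve\to0$, uniformly in $B$.
Since the inequalities that define $\Theta^\lambda$ are strict, a small $r$
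works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A linear change of the unknown keeps $\sigma$ invertible, so we may assume
\eqref{normal}. Take $t_0<t/2$ as in Theorem \ref{local}(ii). Apply
Proposition \ref{trap} and then Lemma \ref{control}, with the constant $K'$ of
Lemma \ref{adm} and $T=t_0/2$. Translate the resulting $f$ in time by $t_0$.

Let $\tilde h^\ve$ be the solution of \eqref{approx} driven by
$\xi+\sigma^{-1}f$. Suppose that the event of Theorem \ref{local}(ii) occurs
and that $\tilde h^\ve$ exists on $[0,2t_0]$. Then $w=\tilde h^\ve-h^\ve$
vanishes at time $t_0$ and, up to a constant, belongs to $\Theta^\lambda$ at
time $t_0+T_1$. From then on it solves \eqref{w} for a time at least $t_0/2$.
This contradicts Proposition \ref{trap}. Thus $\tilde h^\ve$ explodes by time
$2t_0$ with probability at least $1/2$.

The Cameron--Martin formula and the Cauchy--Schwarz inequality now give
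\[
\PP_{h_0}(\tau_\ve\le t)\ge\tfrac14\exp\big(-\|\sigma^{-1}f\|_{L^2}^2\big).
\]
The right-hand side depends neither on $\ve$ nor on $h_0$. By Theorem
\ref{local}(i), it is also a lower bound for $\PP_{h_0}(\tau\le t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nostat}]
After each visit to $\{[h]_\delta\le R\}$, explosion follows within unit time
with conditional probability at least $c(R)>0$. By the strong Markov property,
almost surely the set of times of such visits is bounded. This proves the
first claim on $\{\tau=\infty\}$, and on $\{\tau<\infty\}$ it is part of
Theorem \ref{local}. A stationary solution would have $\tau=\infty$ almost
surely, which Theorem \ref{main} excludes.
\end{proof}

\section{Explosion with probability one for the complex KPZ equation}
\label{total}

Let $\ell=0$ and regard $\sigma\xi$ as a complex noise. Let $Z$ be the global
It\^o solution of
\[
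Z_t=Z_{xx}+Z\cdot\sigma\xi,\qquad Z(0)=e^{h_0}.
\]
By It\^o's formula, $e^{h^\ve-c_\ve t}$ solves this equation with $\xi^\ve$ in
place of $\xi$, for a suitable $c_\ve\in\C$. The solutions of these linear
equations converge to $Z$ by the usual moment estimates (see \cite{BG} for the
real case; the proof is the same). Hence
$Z(t,x)=e^{h(t,x)-h(t,y)}Z(t,y)$ for $t<\tau$. In particular,
\begin{equation}\label{zero}
\text{if $Z(t,\cdot)$ has a zero and does not vanish identically, then }
\tau\le t .
\end{equation}

The process $Z$ will play the role that the Ornstein--Uhlenbeck process has in
\cite{GS}: it guarantees a return to a good set. As $Z$ is not positive, it
could a priori concentrate on high frequencies. The noise prevents this by
feeding the zero mode, a mechanism studied by Hairer and Rosati \cite{HR}. In
this section constants depend only on $\sigma$.

\begin{lema}\label{return}
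There are $c,R>0$ such that, for every $h_0$, with probability at least $c$ we
have $Z(1)\not\equiv0$ and $[Z(1)]_{1/4}\le R\max|Z(1)|$.
\end{lema}

\begin{proof}
Put $\|F\|^2=\int_0^1e^{-\Lambda t}\|F(t)\|_{L^2}^2\,dt$ and
$Z^0(t)=e^{t\partial_x^2}Z(0)=\E Z(t)$. For $t\le1$ the squared $L^2$ norm of
the heat kernel is at most $Ct^{-1/2}$. So the Burkholder inequality in the
Hilbert norm $\|\cdot\|$ gives $\E\|Z-Z^0\|^4\le C\Lambda^{-1}\E\|Z\|^4$. Fix
$\Lambda$ large and use linearity to normalize $\|Z^0\|=1$. Then
$\E\|Z\|^4\le C$, while $\E\|Z\|^2\ge1$ by Jensen's inequality.

The variable $X=\int Z(1)=\int Z(0)+\int_0^1\!\int Z\cdot\sigma\xi$ therefore
satisfies $\E|X|^2\ge c$ and $\E|X|^4\le C$. By the Paley--Zygmund inequality,
$\PP(|X|\ge c)\ge c$.

On the other hand, the standard smoothing estimate for the linear equation
gives $\E[Z(1)]_{1/4}^2\le C\,\E\|Z(t)\|_{L^2}^2$ for $t\le1/2$. Averaging
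over $t$ we obtain $\E[Z(1)]_{1/4}^2\le C$. Markov's inequality completes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{as}]
\textbf{1}. We first produce a stable zero by a winding argument, in the
spirit of \cite{PS}. Let $\vartheta\colon\R\to[0,1]$ be smooth, supported in
$[-\kappa,2+\kappa]$ and equal to one on $[\kappa,2-\kappa]$. Put
\[
\Phi(t)=e^{2\pi it\vartheta}\quad(0\le t\le1),\qquad
\Phi(t)=e^{(t-1)\partial_x^2}\Phi(1)\quad(t\ge1).
\]
Then $\Phi(0)=1$ and $\Phi_t=\Phi_{xx}+f_0\Phi$, where $f_0$ is bounded and
has compact support.

On the bottom side of the rectangle $S=[1,2]\times[-1,1]$, $\Phi$ runs once
around the unit circle. The function $\Phi(1)-1$ is supported within $\kappa$
of $\{0,2\}$. So for small $\kappa$ we have $|\Phi-1|\le1/2$ on the other
three sides. Consequently, every continuous function within $1/4$ of $\Phi$ on
$S$ has a zero in $S$ and none on $\partial S$.

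\smallskip
\noindent\textbf{2}. Condition on the noise up to time one, and assume that
the event of Lemma \ref{return} occurs. Let $\bar x$ maximize $|Z(1)|$. For
small $r$, add $r^{-2}f_0((t-1)/r^2,(x-\bar x)/r)$ to $\sigma\xi$, and set
\[
\hat Z(t,x)=Z(1+r^2t,\bar x+rx)/Z(1,\bar x).
\]
On the circle of length $2\pi/r$ this process solves
$\hat Z_t=\hat Z_{xx}+f_0\hat Z+\sqrt r\,\hat Z\cdot\sigma\hat\xi$, where
$\hat\xi$ is a white noise. Its initial datum satisfies $|\hat Z(0,x)|\le1$
and $|\hat Z(0,x)-1|\le R|rx|^{1/4}$.

By the moment bounds for this linear equation and Kolmogorov's criterion,
$\sup_S|\hat Z-\Phi|\to0$ in probability as $r\to0$, uniformly over such data.
Fix $r\le1/2$ so that this supremum is at most $1/4$ with probability at least
$1/2$. We remove the shift by the Cameron--Martin formula, as in the proof of
Theorem \ref{main}. Step 1, Lemma \ref{return} and \eqref{zero} then give
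$\PP_{h_0}(\tau\le2)\ge c>0$ for all $h_0$. By the Markov property,
$\PP_{h_0}(\tau>2k)\le(1-c)^k$ for every integer $k\ge1$.
\end{proof}

\end{document}
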